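\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\E{\mathsf{E}}
\def\F{\mathbb{F}}
\def\Enc{\mathsf{Enc}}
\def\sgn{\mathsf{sgn}}
\def\poly{\mathrm{poly}}

\title{Composable Sketches versus Streaming:\\ Beyond a Single Round}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Composable sketches handle distributed as well as streamed data, and linear sketches also handle deletions. Both features can be expensive in one pass, but in the known examples a few more passes remove the cost. We show that in general they do not. We give an explicit statistic of unordered datasets of $n$ elements that can be estimated with $O(\log^4 n)$ bits in one pass over any insertion-only stream. When the data is split among $t$ sites, estimating it takes $\Omega(t)$ rounds or polynomial communication, for $t$ up to a fixed power of $n$. Handing the memory state from site to site is therefore optimal, and every mergeable summary needs polynomial size or polynomially many rounds. When deletions are allowed, the product of passes and space must be polynomial, even for quantum algorithms. This last separation also holds for a total Boolean function. On the positive side, every order-invariant composable sketch of $s$ bits can be evaluated exactly under deletions, with $k$ passes and $n^{1/k}\poly(s,\log n)$ bits.
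\end{abstract}

\section{Introduction}

A sketch is \emph{composable}, or \emph{mergeable}~\cite{Agarwal}, if sketches of two datasets can be combined into a sketch of their union. One design then serves for a stream and for data spread over many machines. Cohen, Geri, and Pagh~\cite{CGP} ask which statistics of key frequencies have small composable sketches, and they obtain such sketches for hard statistics by assuming advice or well-behaved frequencies. The hardness they work around comes from streaming lower bounds. This leaves a more basic question open: how much does composability itself take away? The question appears in the Kanpur list of open problems~\cite[Problem 19]{Kanpur}, and it has a companion: how much is lost by supporting deletions?

For a single pass, much is known. Feldman et al.~\cite{Feldman} made every deterministic streaming algorithm for a total, order-invariant function mergeable. They also showed that this fails for promise problems and relations. Algorithms that support deletions (\emph{turnstile} algorithms) are essentially linear sketches~\cite{LNW,HLY}, even on streams of polynomial length~\cite{JLY}. Linear sketches can be exponentially larger than insertion-only algorithms, as triangle counting in bounded-degree graphs shows~\cite{KKP,KP}.

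These separations are fragile. The examples of~\cite{Feldman} become easy with a second round, and bounded-degree triangle counting becomes easy with a second pass. Approximate matching is more resistant: one greedy pass suffices without deletions, and in near-linear space $\Theta(\log\log n)$ passes are necessary and sufficient with them~\cite{ABKNS}. Extra passes are routine in practice, and the samplers in~\cite{CGP} use one to collect exact frequencies. It is thus natural to hope that composability and deletions always come at the price of a polylogarithmic number of rounds. We know of no earlier example that rules this out.

\medskip
{\bf Rounds do not buy composability.}
A streaming algorithm can be run on $t$ sites in $t$ rounds, by passing its memory along. We show that nothing substantially better is possible in general (Theorem~\ref{thm:main}). There is a statistic, defined on all datasets, with a one-pass algorithm of $O(\log^4 n)$ bits, for which fewer than $t/512$ rounds force $n^{\Omega(1)}$ bits of communication. The number of sites can be polynomial in $n$. The bound applies to all mergeable summaries, including those whose merge rule is randomized or depends on the order of merging.

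\medskip
{\bf Passes do not buy deletions.}
For the same statistic, a $p$-pass turnstile algorithm with $s$ bits, or qubits, must have $ps=n^{\Omega(1)}$. We obtain the same separation for a total Boolean function (Theorem~\ref{thm:bool}).

\medskip
{\bf Composability does buy deletions.}
Many sketches in use, such as MinHash, HyperLogLog, and hash-based bottom-$k$ samples, are functions of the frequency vector once the hash is fixed. Every composable sketch of this kind can be evaluated exactly under deletions, with $O(\log n)$ passes and polynomial overhead in size (Theorem~\ref{thm:maps}). This holds for any task that the sketch is used for. So no sketch of this kind could have given the preceding separation. It also follows that our Boolean function has no small sketch of this kind unless the number of rounds is polynomial, in contrast with the deterministic theorem of~\cite{Feldman}.

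\medskip
{\bf Techniques.}
The difficulty is in the upper bound. To be hard for many rounds, a problem must force a long chain of dependent lookups. But the order of the stream is adversarial, so the data needed for each lookup can be made to arrive too early. We use two ideas to prevent this. First, tables are encoded so that \emph{any} polynomially small fraction of the encoding reveals any requested entry to a small-space reader. Second, the data contains many chains, each alternating between the two halves of a different bipartition of the sites. Every chain is hard for the sites, but no single order obstructs more than a few of them, so a secretly chosen chain can be followed to its end.

The code combines curve decoding of Reed--Muller codes~\cite{GS} with expander-based distance amplification in the style of~\cite{ABNNR}. Locally decodable codes were used for streams in a fixed order with corruptions in~\cite{GZ,GGS}. Our round bound follows the pointer-chasing arguments of~\cite{NW,Yehudayoff}. The positive result combines an exchange argument from~\cite{ES} with iterated sampling as in~\cite{Clarkson,LMSV}.

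Our hard statistics are built for the purpose, and they depend on the identities of the keys. We make no claim about statistics that depend only on the multiset of frequencies, and we have not optimized exponents.

\medskip
{\bf Organization.}
Section~\ref{sec:prelim} defines the models, and Section~\ref{sec:code} describes the code. The main separation is in Section~\ref{sec:main}, the positive result in Section~\ref{sec:maps}, and the Boolean separation in Section~\ref{sec:bool}.

\section{Preliminaries}\label{sec:prelim}

A dataset is a multiset of keys from a universe $[N]$. We identify it with its frequency vector $x\in\mathbb{N}^N$ and write $|x|=\sum_j x_j$. A key is \emph{active} if its frequency is positive. A statistic is any function of $x$. Logarithms are in base 2.

An algorithm must succeed with probability $2/3$ on every input, where the input and its order are fixed before the coins are tossed. Our lower bounds allow unlimited computation and free shared randomness. The one-pass algorithms of Sections~\ref{sec:main} and~\ref{sec:bool} are charged for all their memory, including stored random bits.

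\paragraph{Streams.}
An \emph{insertion-only} stream lists the elements of the dataset in any order. A \emph{strict turnstile} stream also contains deletions, and no frequency ever becomes negative. Our turnstile lower bounds use only streams of polynomial length.

\paragraph{Rounds.}
In the distributed model the dataset is split among $t$ sites. In each round, all sites simultaneously write messages on a public board. The answer is computed from the final board, and the communication is its total length.

In an \emph{$r$-round mergeable summary} of size $s$, each site produces $s$ bits per round. These are merged by some rule, and the result is announced before the next round. Such a summary gives an $r$-round protocol with communication $rts$.

\paragraph{Composable maps.}
A \emph{composable map} of size $s$ is a function $S$ from $\{x:|x|\le n\}$ to $\{0,1\}^s$ such that $S(x)$ and $S(y)$ determine $S(x+y)$ whenever $|x+y|\le n$. A randomized sketch may draw $S$ from any distribution. A multi-round sketch may choose each map according to the earlier results.

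\subsection{Turnstile Algorithms and Characters}

The characters of $\mathbb{Z}_Q^N$ are the $Q^N$ functions $\theta(x)=\exp(2\pi\mathrm{i}\langle a,x\rangle/Q)$. The following standard argument expresses a turnstile algorithm through them.

\begin{lemma}\label{lem:fourier}
Consider a $p$-pass strict turnstile algorithm with $s$ bits or qubits that accepts or rejects, and let $Q=100n$. There is a function $P=\sum_\theta c_\theta\theta$ on $\mathbb{Z}_Q^N$ with $\sum_\theta|c_\theta|\le 2^{O(ps)}$ and the following property. For every $x\in\{0,1\}^N$ with $|x|\le n$, the value $P(x)$ is within $0.01$ of an average of acceptance probabilities on streams of length at most $2NQ$ with final vector $x$.
\end{lemma}
\begin{proof}
For $u,v\in\{0,\dots,Q-1\}^N$, let $A(u,v)$ be the acceptance probability on the stream that inserts $u$ and then deletes $v$. (On an illegal stream the algorithm is still confined to its $s$ bits.) Put $P(x)=\E_u A(u,(u-x)\bmod Q)$ for uniform $u$. With probability at least $1-n/Q$ we have $u\ge x$, and then the stream is legal and ends at $x$.

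By convexity we may fix the shared randomness. Two parties holding $u$ and $v$ can run the algorithm with $C\le 2ps$ bits of communication. Hence $A(u,v)=\langle\alpha(u),\beta(v)\rangle$, where the vectors have one coordinate in $[0,1]$ for each transcript, and so have norm at most $2^{C/2}$. For a $C$-qubit protocol, such a factorization with norms $2^{O(C)}$ is given in~\cite{LS}. Expanding $\alpha$ and $\beta$ in characters gives $c_\theta=\langle\hat\alpha(\theta),\hat\beta(\theta)\rangle$. The Cauchy--Schwarz inequality and Parseval's identity now give $\sum_\theta|c_\theta|\le2^{O(C)}$.
\end{proof}

\section{Random Access in Arbitrary Order}\label{sec:code}

Throughout the paper $h$ is a sufficiently large power of two, and
\[
q=h^4,\qquad m=h^{h/2},\qquad n_0=m^{24}.
\]
Note that $\log m=(h/2)\log h$. We encode a table of $m^2$ bits as a set of $n_0$ keys.

Fix $H\subset\F_q$ with $|H|=h$, and index a table $\tau\in\{0,1\}^{m^2}$ by the grid $H^h$. Shorter tables are padded with zeros. Let $\varphi_\tau:\F_q^h\to\F_q$ be the polynomial of degree less than $h$ in each variable that agrees with $\tau$ on the grid. Its total degree is at most $h(h-1)$.

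A \emph{walk} $\omega$ consists of a start $v_0\in\F_q^h$ and $h$ pairs $(a_j,b_j)\in\F_q^2$. It visits $v_0$ and the points $v_j=v_{j-1}+b_j(1,a_j,\dots,a_j^{h-1})$. There are $q^{3h}=n_0$ walks. Define
\[
\Enc_h(\tau)=\{(\omega,\varphi_\tau(v_0),\dots,\varphi_\tau(v_h)) : \omega\text{ a walk}\}.
\]
The universe of possible keys has size $n_0q^{h+1}\le m^{34}$.

\begin{lemma}\label{lem:read}
There is a randomized one-pass \emph{reader} with $O(\log^2m)$ bits that is given an index $z\in H^h$ and a stream of elements of $\Enc_h(\tau)$, and either returns $\tau(z)$ or reports failure. If the stream is independent of the reader's coins and contains at least $n_0/m$ distinct elements, the failure probability is at most $8/h^3$.
\end{lemma}
\begin{proof}
The walks are those of an undirected Cayley multigraph on $\F_q^h$. Each nontrivial eigenvalue of its transition matrix is the probability that a certain nonzero polynomial of degree less than $h$ vanishes at a random point of $\F_q$. So these eigenvalues lie in $[0,h^{-3}]$. By the hitting property of expanders~\cite[Theorem 3.6]{HLW}, a random walk of $h$ steps stays inside a set of density $\mu$ with probability at most $(\mu+h^{-3})^h$. For $\mu\le1/h$ this is at most $(2/h)^h<1/m$. Hence the set $U$ of points visited by the walks in the stream has density greater than $1/h$.

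The reader draws uniform $u,u'\in\F_q^h$ and considers the curve $\gamma(\lambda)=z+\lambda u+\lambda^2u'$. Whenever an element reveals $\varphi_\tau(\gamma(\lambda))$ for a new $\lambda\ne0$, it stores $\lambda$ and this value, until it has $2h^2$ of them. Since $\varphi_\tau\circ\gamma$ has degree less than $2h^2$, it can then interpolate the value at $0$, which is $\tau(z)$. This takes $O(h^2\log q)=O(\log^2m)$ bits.

The points $\gamma(\lambda)$ for $\lambda\ne0$ are uniform and pairwise independent. The number of them in $U$ therefore has mean at least $h^3/2$ and variance at most its mean. By Chebyshev's inequality, it is below $h^3/4$ with probability at most $8/h^3$. Finally, $h^3/4\ge2h^2$.
\end{proof}

To define statistics on all datasets, we also need to recognize encodings. The families we use have the following form, which we call a \emph{linear format}. There are $n$ \emph{positions}, and a valid dataset has exactly one element for each position. The element consists of the position and $O(\log n)$ \emph{slots} with values in $\F_q$, where $q\le n$. The slot values are $\F_q$-linear functions of an arbitrary underlying bit string, and each of its bits appears unchanged in a designated slot. The coefficients and the designated slots are computable in $O(\log n)$ space.

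The code $\Enc_h$ has this form. Its positions are the walks, its coefficients are Lagrange coefficients, and $\tau(z)$ appears in the first slot of a walk that starts at $z$.

\begin{lemma}\label{lem:valid}
Validity in a linear format can be tested in one pass with $O(\log n)$ bits and error $O(1/n)$.
\end{lemma}
\begin{proof}
Draw $\xi$ uniformly from an extension of $\F_q$ of size between $n^3$ and $n^4$, and identify the positions with distinct elements of this field. Reject if the stream does not have exactly $n$ elements, or if a designated slot holds a value other than $0$ or $1$. Compare the product of $\xi-\pi$ over the positions $\pi$ in the stream with the same product over all positions. This tests that every position occurs once.

It remains to test the equations $y_o=\sum_c A_{o,c}\,y_{o(c)}$. Here $y_o$ is the value in slot number $o$, the index $c$ ranges over the underlying bits, and $o(c)$ is the designated slot of $c$. We check that
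\[
\sum_o\xi^{o}\Big(y_o-\sum_cA_{o,c}\,y_{o(c)}\Big)=0 .
\]
The left side is a linear form in $y$ whose coefficients are computable from $\xi$ in $O(\log n)$ space, so it can be accumulated in any order. Both tests are polynomial identities in $\xi$ of degree $O(n\log n)$, which gives the error bound.
\end{proof}

\section{A Statistic That Does Not Compose}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $t$ be a power of two with $2^{10}\le t\le m^{1/8}$, and let $n=tn_0$. There is an explicit statistic $F$ with values in $[-1,1]$, defined on all datasets over a universe of size $\poly(n)$ and zero unless $|x|=n$, with the following properties.
\begin{enumerate}
\item[(i)] One pass over any insertion-only stream suffices to estimate $F$ within $\pm0.1$, using $O(\log^4n)$ bits.
\item[(ii)] Any protocol for $t$ sites that estimates $F$ within $\pm1/2$ in fewer than $t/512$ rounds communicates at least $\sqrt m\ge n^{1/49}$ bits.
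\item[(iii)] Any $p$-pass strict turnstile algorithm with $s$ bits or qubits that estimates $F$ within $\pm1/2$ has $ps=\Omega(t\log n)$.
\end{enumerate}
\end{theorem}

By (i), $t$ rounds with one message of $O(\log^4n)$ bits each are enough. So the number of rounds in (ii) is optimal up to a constant factor. Taking $t$ as large as possible gives the following.

\begin{corollary}
For $t=m^{1/8}=n^{1/193}$, every $r$-round mergeable summary of size $s$ for $F$ has $r\ge t/512$ or $s\ge t^2$. Every $p$-pass turnstile algorithm for $F$ with space $s$ has $ps=\Omega(n^{1/193})$.
\end{corollary}
\begin{proof}
If $r<t/512$, then (ii) gives $t^2s\ge rts\ge\sqrt m=t^4$. The second claim follows from (iii).
\end{proof}

\subsection{Construction}

Let $T=t/512$, which is even. A \emph{chain} $g$ is a sequence of $T$ functions
\[
g_j=(f_j,\varepsilon_j):[m]\to[m]\times\{\pm1\},\qquad j=1,\dots,T,
\]
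called its \emph{levels}. Its pointers are $z_0=1$ and $z_j=f_j(z_{j-1})$, and its sign is
\[
\sgn(g)=\prod_{j=1}^T\varepsilon_j(z_{j-1}).
\]

Identify the sites with the vectors $i\in\F_2^{\log t}$. A \emph{route} is a nonzero vector $\rho$ in the same space. It splits the sites into two halves according to the \emph{color} $\langle\rho,i\rangle\in\{0,1\}$. An instance consists of one chain $g^\rho$ for each of the $t-1$ routes. Site $i$ holds level $j$ of $g^\rho$ exactly when $j\equiv\langle\rho,i\rangle\pmod2$.

The levels held by site $i$ form a table $\tau_i$ of $(t-1)(T/2)\,m\log(2m)\le m^2$ bits. The dataset of the instance is
\[
x=\bigcup_i\ \{i\}\times\Enc_h(\tau_i).
\]
These datasets are called valid. Each level is held by some site, so a valid dataset determines its chains, and the valid datasets form a linear format. We define
\[
F(x)=\frac1{t-1}\sum_{\rho\ne0}\sgn(g^\rho)
\]
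for valid $x$, and $F(x)=0$ for all other datasets.

\subsection{The Streaming Algorithm}

The algorithm runs the test of Lemma~\ref{lem:valid} and outputs $0$ if it fails. In parallel, it follows a constant number of independent uniform routes and averages their results.

Cut the stream into $2T$ \emph{windows} of $256n_0$ consecutive elements. To follow a route $\rho$, the algorithm keeps the next level $j$, the pointer $z_{j-1}$, and the product of the signs seen so far. In each window it runs $\Theta(\log m)$ independent \emph{trials}, as follows.
\begin{enumerate}
\item Choose a uniform offset in the window. Let $i$ be the site of the element that arrives there. Give up if site $i$ does not hold level $j$ of $g^\rho$.
\item Start one reader for each of the $\log(2m)$ bits of $g^\rho_j(z_{j-1})$ in $\tau_i$. Feed the readers all elements of site $i$ from the offset to the end of the window.
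\end{enumerate}
If all readers of some trial succeed, the route advances by one level at the end of the window. Its result is $\sgn(g^\rho)$ if it completes all $T$ levels, and $0$ otherwise.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
There are $O(\log^2m)$ readers at any time, so the space is $O(\log^4n)$. Invalid datasets are handled by the test. Fix a valid dataset and an order.

Call a window \emph{balanced} for $\rho$ if each color accounts for at least a quarter of its elements. Let $w_i$ be the fraction of a given window that comes from site $i$. Then $\sum_iw_i=1$ and $w_i\le1/256$. For $i\ne i'$, the mean of $(-1)^{\langle\rho,i+i'\rangle}$ over routes is $-1/(t-1)<0$. Hence
\[
\E_\rho\Big(\sum_iw_i(-1)^{\langle\rho,i\rangle}\Big)^2\le\sum_iw_i^2\le\frac1{256}.
\]
In an unbalanced window the sum in parentheses exceeds $1/2$ in absolute value. So each window is unbalanced for at most a $1/64$ fraction of the routes. By Markov's inequality, all but a $1/32$ fraction of the routes have at least $T$ balanced windows.

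Consider a balanced window, and condition on everything before it. Call an offset \emph{good} if its site holds the required level and has at least $n_0/(8t)$ elements from that offset to the end of the window. At least $64n_0$ offsets meet the first condition. At most $n_0/(8t)$ offsets per site violate the second, which is $n_0/8$ in total. So at least $1/8$ of the offsets are good.

Since $n_0/(8t)\ge n_0/m$, Lemma~\ref{lem:read} applies at a good offset. The probability that some reader of the trial fails is then at most $8\log(2m)/h^3\le1/2$. Each trial therefore succeeds with probability at least $1/16$, and the route advances with probability at least $1-m^{-2}$.

Readers never return a wrong bit. Thus the result of a uniform route $\rho$ equals $\sgn(g^\rho)$, except with probability $1/32+1/m$, in which case it is $0$. Its expectation is within $0.04$ of $F(x)$. Averaging a sufficiently large constant number of routes gives error at most $0.1$ with probability $0.99$.
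\end{proof}

\subsection{Lower Bound on Rounds}

Both lower bounds use the same distributions. The sign of a uniformly random chain is a uniform element of $\{\pm1\}$. Under $D_+$ the chains are independent and uniform conditioned on having sign $+1$, so $F=1$. Under $D_-$ they are conditioned on sign $-1$, so $F=-1$.

We pass from $D_+$ to $D_-$ in $t-1$ \emph{hybrid steps}, changing the conditioning of one route $\rho$ at a time. In such a step we fix all the other chains. The data of the sites of color $1$ is then a function of the odd levels of $g^\rho$. The data of the remaining sites is a function of the even levels.

\begin{lemma}\label{lem:rounds}
Alice holds the odd levels of a uniform chain $g$, and Bob holds the even levels. They run a deterministic protocol with at most $T-1$ simultaneous rounds and $C$ bits. The laws of the board given $\sgn(g)=1$ and given $\sgn(g)=-1$ are within total variation distance $2T\eta$, where $\eta=\sqrt{(C+T\log(2m))/m}$.
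\end{lemma}
\begin{proof}
Add silent rounds so that there are exactly $T-1$. Let $y_j=g_j(z_{j-1})$, and let $B_j$ consist of the first $j$ rounds of the board together with $y_1,\dots,y_j$. Each part of $B_j$ is a function of the earlier parts and one player's input. The two inputs are therefore independent given $B_j$. Let $\delta_j$ be the expected total variation distance from uniform of the law of $y_{j+1}$ given $B_j$. Then $\delta_0=0$. We claim that $\delta_{j+1}\le\delta_j+\eta$.

By symmetry, suppose that Alice holds level $j+1$ and Bob holds level $j+2$. Let $M_A$ and $M_B$ be their messages in round $j+1$. Given $B_j$, the pair $(M_A,y_{j+1})$ is independent of the pair $(M_B,g_{j+2})$. So $g_{j+2}$ has the same law given $B_{j+1}$ as given $(B_j,M_B)$.

For $u\in[m]$, let $d(u)\in[0,1]$ be the distance from uniform of the law of $g_{j+2}(u)$ given $(B_j,M_B)$. Then $\delta_{j+1}=\E\,d(z_{j+1})$. Given $B_j$, the pointer $z_{j+1}$ is independent of the function $d$, and its expected distance from uniform is at most $\delta_j$. Consequently,
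\[
\delta_{j+1}\le\delta_j+\frac1m\sum_u\E\,d(u)
\le\delta_j+\sqrt{\frac1m\sum_uI\big(g_{j+2}(u);B_j,M_B\big)},
\]
by the inequalities of Pinsker and Jensen. The values $g_{j+2}(u)$ are independent, so the sum of mutual informations is at most the entropy of $(B_j,M_B)$. That entropy is at most $C+T\log(2m)$, which proves the claim.

Hence $\delta_{T-1}\le T\eta$. The variable $B_{T-1}$ determines the board and all factors of $\sgn(g)$ except the last, which is part of $y_T$. So the pair (board, $\sgn(g)$) is within distance $T\eta$ of the board paired with an independent uniform sign. This distance is half the distance between the two conditional laws.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Give site $i$ the elements $\{i\}\times\Enc_h(\tau_i)$. A correct protocol distinguishes $D_+$ from $D_-$ with advantage at least $1/3$, and we may fix its coins while keeping this advantage. In each hybrid step, Alice can simulate the sites of color $1$ and Bob the others. Lemma~\ref{lem:rounds} then gives $1/3\le2tT\eta$, that is,
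\[
C+T\log(2m)\ge\frac m{36t^2T^2}=\frac{2^{18}m}{36t^4}\ge2\sqrt m .
\]
Since $T\log(2m)\le\sqrt m$, we get $C\ge\sqrt m$.
\end{proof}

\subsection{Lower Bound under Deletions}

A character is a product of one factor for each site. We show that such products are almost uncorrelated with the sign of a chain.

\begin{lemma}\label{lem:corr}
Let $g$ be a uniform chain. Let $\theta_A$ be a complex function of its odd levels and $\theta_B$ a complex function of its even levels, both bounded by $1$ in modulus. Then
\[
\big|\E[\theta_A\theta_B\,\sgn(g)]\big|\le m^{-(T-1)/2}.
\]
\end{lemma}
\begin{proof}
Put $e_j(u,u')=\varepsilon_j(u)\,I_{f_j(u)=u'}$. For fixed $j$, these $m^2$ random variables have second moment $1/m$ and are pairwise orthogonal. Indeed, different $u$ involve independent signs, and different $u'$ with the same $u$ involve disjoint events.

For $y\in[m]^T$, with $y_0=1$, define
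\[
\alpha_y=\prod_{j\text{ odd}}e_j(y_{j-1},y_j),\qquad\beta_y=\prod_{j\text{ even}}e_j(y_{j-1},y_j).
\]
Then $\sgn(g)=\sum_y\alpha_y\beta_y$. Each $\alpha_y$ and $\beta_y$ has second moment $m^{-T/2}$. As $T$ is even, the $\beta_y$ are pairwise orthogonal. The $\alpha_y$ do not depend on $y_T$, and they are orthogonal for distinct $(y_1,\dots,y_{T-1})$. Bessel's inequality gives
\[
\sum_y|\E\,\theta_A\alpha_y|^2\le m\cdot m^{-T/2},\qquad\sum_y|\E\,\theta_B\beta_y|^2\le m^{-T/2}.
\]
By independence, the expectation in the lemma equals $\sum_y\E[\theta_A\alpha_y]\,\E[\theta_B\beta_y]$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Accept when the estimate is positive, and let $P$ be the function from Lemma~\ref{lem:fourier}. Then $\E_{D_+}P-\E_{D_-}P\ge1/3-0.02>1/4$.

In a hybrid step for route $\rho$, every character factors as $\theta(x)=\theta_A\theta_B$. The step changes its expectation by $2|\E[\theta_A\theta_B\,\sgn(g^\rho)]|$, which Lemma~\ref{lem:corr} bounds. Summing over steps and characters,
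\[
\tfrac14\le2^{O(ps)}\cdot2t\,m^{-(T-1)/2}.
\]
Since $T\ge2$ and $t\le m^{1/8}$, it follows that $ps=\Omega(T\log m)=\Omega(t\log n)$.
\end{proof}

\section{Composable Maps Tolerate Deletions}\label{sec:maps}

In this section we count only the bits stored between updates. Computation and hash functions are free.

\begin{theorem}\label{thm:maps}
Let $S$ be a composable map of size $s$ on datasets with $|x|\le n$, and let $1\le k\le\lceil\log n\rceil$. There is a $k$-pass turnstile algorithm that outputs $S(x)$ exactly with probability $1-\delta$, using
\[
n^{1/k}\cdot\poly\big(s,\log(nN/\delta)\big)
\]
bits. Each pass computes a linear sketch that is chosen according to the earlier passes.
\end{theorem}

\begin{remark}
Extra passes cannot be avoided. The largest active key is a composable map of $O(\log N)$ bits. Finding it in one turnstile pass takes $\Omega(N)$ bits, by reduction from augmented indexing: one player inserts a set, and the other deletes its part above the queried index.
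\end{remark}

The idea is that a small sample acts as a catalyst. In its presence, most other keys affect $S$ only through a few linear functions of their frequencies.

Write $x\equiv y$ if $S(x)=S(y)$ and $|x|=|y|$. There are at most $2^\sigma$ equivalence classes, where $\sigma=s+\lceil\log(n+1)\rceil$. By composability, $x\equiv y$ implies $x+z\equiv y+z$ whenever $|x+z|\le n$. All replacements below preserve the total, so this condition always holds. We write $1_A$ for the indicator vector of a set $A$, and $e_j$ for $1_{\{j\}}$.

Let $K=2\sigma+2$ and $B=K\sigma$. A \emph{block} is a set of $B$ active keys.

\subsection{Three Lemmas}

\begin{lemma}\label{lem:leader}
Every block $Y$ contains a key $a$, called its \emph{leader}, such that $1_Y\equiv Ke_a+z$ for some $z\ge0$.
\end{lemma}
\begin{proof}
We use the exchange argument of~\cite{ES}. Let $y$ be the lexicographically smallest vector that is supported in $Y$ and equivalent to $1_Y$. Suppose its support has more than $\sigma$ keys. Then the support has distinct subsets $I,O$ with $1_I\equiv1_O$. Both $y-1_I+1_O$ and $y-1_O+1_I$ are equivalent to $y$, and one of them is smaller, a contradiction. So $y$ has at most $\sigma$ nonzero coordinates. They sum to $K\sigma$, and hence one is at least $K$.
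\end{proof}

Fix one leader for every block. A \emph{basis} is a collection of $\sigma$ disjoint blocks. Let $A$ be its set of leaders. The basis \emph{spans} a key $j$ if
\[
e_j+1_{I_j}\equiv1_{O_j}\qquad\text{for some }I_j,O_j\subseteq A.
\]
For each spanned key fix such a pair, and put $d_j=1_{O_j}-1_{I_j}\in\{-1,0,1\}^A$. These notions depend only on $A$.

\begin{lemma}\label{lem:absorb}
Let $c$ be the indicator vector of the union of the blocks of a basis. Let $y,y'\ge0$ be supported on spanned keys, with $|y|=|y'|\le n-|c|$ and $\sum_jy_jd_j=\sum_jy'_jd_j$. Then $c+y\equiv c+y'$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:leader}, $c\equiv K1_A+z$ for some $z\ge0$. It therefore suffices to show that $K1_A+y\equiv K1_A+y'$. We call the part $K1_A$ the reserve.

Match the elements of $y$ with those of $y'$, and assign the vector $d_j-d_{j'}$ to each matched pair $(j,j')$. These vectors sum to zero and have maximum norm at most $2$. The Steinitz lemma~\cite{GrS} states that vectors of norm at most $1$ in $\mathbb{R}^\sigma$ with sum zero can be ordered so that all partial sums have norm at most $\sigma$. Order the pairs so that all partial sums have maximum norm at most $2\sigma$.

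Process the pairs in this order. For $(j,j')$, replace $e_j+1_{I_j}$ by $1_{O_j}$, and then replace $1_{O_{j'}}$ by $e_{j'}+1_{I_{j'}}$. The copies of leaders are taken from the reserve and returned to it, so it changes by $d_j-d_{j'}$. Before each pair, every coordinate of the reserve is at least $K-2\sigma=2$. Both replacements are therefore possible, and both preserve the equivalence class. At the end, $y$ has become $y'$ and the reserve is again $K1_A$.
\end{proof}

Let $J=\lceil(\sigma+1)B\ln n\rceil+1$ and $X=(J+2)\sigma B$.

\begin{lemma}\label{lem:cover}
Every set $Y$ of active keys contains at most $J$ bases that together span all but at most $X$ keys of $Y$.
\end{lemma}
\begin{proof}
Let $Y'$ be the set of keys of $Y$ that are not yet spanned or used in a block. Suppose that $|Y'|\ge(\sigma+1)B$, and draw $\sigma+1$ disjoint random blocks from $Y'$.

Their leaders have $2^{\sigma+1}$ subsets, so two distinct subsets have equivalent indicator vectors. A leader in their symmetric difference is spanned by the other $\sigma$ blocks. By exchangeability, the last block contains a key spanned by the first $\sigma$ blocks with probability at least $1/(\sigma+1)$.

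Given the first $\sigma$ blocks, the last block is a uniform set of $B$ of the remaining keys. So some choice of the first $\sigma$ blocks spans at least a $1/((\sigma+1)B)$ fraction of the remaining keys. Add this basis and repeat. Since $|Y|\le n$, the process stops within $J$ steps. At most $J\sigma B+(\sigma+1)B\le X$ keys are left unspanned.
\end{proof}

\subsection{Implementation and Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:maps}]
Let $Z=2X+\lceil8J\sigma\ln(N+1)+8\ln(2k/\delta)\rceil$ and $U_0=[N]$. In pass $i=1,\dots,k$, the algorithm does the following.
\begin{enumerate}
\item Sample each key of $U_{i-1}$ with probability $p_i=\min\{1,Z/n^{1-i/k}\}$, using a fresh hash function.
\item Recover the active sampled keys and their exact frequencies, assuming there are at most $2Zn^{1/k}$ of them. This is a linear sketch: $2b$ power sums modulo a prime larger than $n$ and $N$ determine a vector with at most $b$ nonzero entries.
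\item Apply Lemma~\ref{lem:cover} to the recovered keys. Assign every unsampled key of $U_{i-1}$ that is spanned by one of the new bases to the first such basis. Let $U_i$ consist of the keys of $U_{i-1}$ that are neither sampled nor assigned.
\end{enumerate}
Membership in $U_i$ and the assignment of a key can be computed from the stored bases and the hash functions. Since $p_k=1$, every key is eventually sampled or assigned, and no key is assigned in the last pass. During the last pass the algorithm also computes, for each earlier basis, the sums $\sum_jx_j$ and $\sum_jx_jd_j$ over the keys assigned to it. The space is as claimed, since $Z=\poly(s,\log(nN/\delta))$.

We show by induction that $U_i$ has at most $n^{1-i/k}$ active keys, except with probability $\delta/k$ per pass. Given the claim for $i-1$, the expected number of active sampled keys is at most $Zn^{1/k}$. By a Chernoff bound, recovery fails with probability at most $e^{-Z/3}$. If $p_i=1$, then $U_i$ is empty.

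Otherwise, fix a family of at most $J$ leader sets that leaves more than $n^{1-i/k}$ active keys of $U_{i-1}$ unspanned. The number of these keys in the sample has mean at least $Z\ge2X$. So it is at most $X$ with probability at most $e^{-Z/8}$. There are at most $(N+1)^{J\sigma}$ families. By a union bound, the family given by Lemma~\ref{lem:cover} is one of these with probability at most $\delta/(2k)$. This completes the induction.

Finally, the algorithm finds any $x'\ge0$ that agrees with $x$ on the sampled keys and has the same two sums for every basis. Such a vector exists, because $x$ is one. All blocks consist of active sampled keys, so they are present in both $x$ and $x'$. Applying Lemma~\ref{lem:absorb} to one basis at a time gives $x\equiv x'$. The algorithm outputs $S(x')=S(x)$.
\end{proof}

\section{A Total Boolean Function}\label{sec:bool}

The statistic $F$ is only estimated. We now give a function that is decided exactly, with bounded error, on every dataset.

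\begin{theorem}\label{thm:bool}
For infinitely many $n$ there is an explicit Boolean function $G$, defined on all datasets over a universe of size $\poly(n)$ and zero unless $|x|=n$, with the following properties.
\begin{enumerate}
\item[(i)] One pass over any insertion-only stream suffices to compute $G$, using $O(\log^4n)$ bits.
\item[(ii)] Any $p$-pass strict turnstile algorithm for $G$ with $s$ bits or qubits has $ps=n^{\Omega(1)}$.
\item[(iii)] Any algorithm for $G$ that uses $r$ rounds of randomized composable maps of size $s$ has $rs=n^{\Omega(1)}$.
\end{enumerate}
\end{theorem}

Let $\ell=m/2$ and $M=m^{80}$. An instance consists of pointers $w\in[M]^\ell$ and a table $R:[\ell]\times[M]\to\{\pm1\}$. Its value is
\[
v_R(w)=\prod_{j=1}^\ell R(j,w_j).
\]
The pointers take at most $m^2$ bits. The table fits in the code with parameter $h'=64h$, whose associated value $m'=(h')^{h'/2}$ satisfies $m^{64}\le m'\le m^{128}$. The valid datasets are the Cartesian products
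\[
\Enc_h(w)\times\Enc_{h'}(R),
\]
in which each pair is one key. They have $n=(mm')^{24}$ elements. Let $G(x)=1$ if $x$ is valid and its value is $1$, and $G(x)=0$ otherwise.

\begin{proof}[Proof of Theorem~\ref{thm:bool}]
(i) Test validity by applying Lemma~\ref{lem:valid} to each of the two components, with pairs of walks as positions. Cut the stream into $m=2\ell$ equal windows. In a valid dataset, each window contains at least a $1/m$ fraction of the elements of each factor. So Lemma~\ref{lem:read} applies to both factors in every window.

Read $w_j$ in window $2j-1$ and $R(j,w_j)$ in window $2j$, and keep the running product. With $O(\log n)$ independent readers per bit, all reads succeed with probability $1-1/n$. The space is $O(\log^4n)$.

(ii) Let $N_0\le m^{34}$ be the size of the universe of $\Enc_h$. Let $Q=100n_0$ and $a=\lceil N_0\log Q\rceil$, so that $2a\le\sqrt M$. We first find a table $R$ for which $v_R$ has small correlation with all characters of $\mathbb{Z}_Q^{N_0}$. For uniform $w$, put
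\[
X_\theta=\E_w\big[\theta(\Enc_h(w))\,v_R(w)\big].
\]
Choose $R$ uniformly, and expand $\E_R|X_\theta|^{2a}$ as an average over $2a$ independent copies of $w$. A tuple of copies contributes zero unless, for every $j$, its $j$th pointers can be matched into equal pairs. Any other tuple contributes at most $1$ in modulus. There are at most $(2a)^a$ matchings for each $j$, so
\[
\E_R|X_\theta|^{2a}\le(2a/M)^{a\ell}\le M^{-a\ell/2}.
\]
By Markov's inequality, $|X_\theta|\ge2M^{-\ell/4}$ with probability at most $4^{-a}$. There are $Q^{N_0}\le2^a$ characters. Hence some $R$ has $|X_\theta|<2M^{-\ell/4}$ for all $\theta$. Fix this $R$.

A turnstile algorithm for $G$ gives one with the same passes and space on the small universe. An update to a key $e$ is replaced by the same update to every key of $\{e\}\times\Enc_{h'}(R)$. On the final vector $\Enc_h(w)$, this algorithm decides whether $v_R(w)=1$. Let $P$ be its function from Lemma~\ref{lem:fourier}. Then
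\[
\tfrac14\le\E_w\big[(2P(\Enc_h(w))-1)\,v_R(w)\big]\le2^{O(ps)}\cdot2M^{-\ell/4}.
\]
It follows that $ps=\Omega(m\log m)=n^{\Omega(1)}$.

(iii) Simulate each round by Theorem~\ref{thm:maps}, with $k=\lceil\log n\rceil$ and $\delta=1/(100r)$, and store the results of the earlier rounds. After a constant number of repetitions, this gives a turnstile algorithm that is correct on valid datasets and has passes and space $\poly(r,s,\log n)$. The proof of (ii) uses only valid datasets, so $rs=n^{\Omega(1)}$.
\end{proof}

\begin{remark}
Valid datasets contain each key at most once. Randomness that a sketch draws for each arriving element can therefore be drawn in advance for each key. So (iii) also covers sketches that use fresh randomness per element, provided that merging is associative and commutative.
\end{remark}

\section{Conclusion}

We showed that the cost of composability, and the cost of deletions, cannot in general be paid with a few additional rounds. A single pass in polylogarithmic space can do work that needs polynomially many rounds of sketching or polynomially many turnstile passes. Order-invariant composable sketches behave differently: all of them survive deletions with logarithmically many passes.

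Three questions remain open. Does Theorem~\ref{thm:maps} extend, at the level of the task being solved, to mergeable summaries whose state depends on the order of merging? Does the round bound of Theorem~\ref{thm:main} hold for a total Boolean function? Is there a comparable gap for a statistic that arises in applications?

\end{document}
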